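\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pt}{\partial}
\newcommand{\Lop}{\mathcal L}
\newcommand{\AN}{\mathcal A_\eps^N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
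\DeclareMathOperator*{\elimsup}{ess\,lim\,sup}

\title[Observability up to the critical Bloch energy]
{Uniform boundary observability for periodic wave equations up to the first critical Bloch energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two-sided boundary observability, uniformly in the period $\eps$, for Dirichlet waves in a periodic medium whose data are spanned by eigenfunctions with eigenvalues at most $\bar\mu\eps^{-2}$. This is the conjectured optimal order; the best earlier order was $\eps^{-4/3}$. For H\"older coefficients and $C^{1,\alpha}$ domains, every $\bar\mu$ below the first critical Bloch energy $\mu_*$ is admissible. No $\bar\mu>\mu_*$ is admissible, provided the first two bands do not touch at energy $\mu_*$. For small $\bar\mu$, the observability inequality also holds for measurable coefficients, in Lipschitz domains, and from a part of the boundary. The proofs use lattice translations in place of correctors.
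\end{abstract}

\maketitle

\section{Introduction}

This paper determines which low frequencies of a wave in a finely periodic medium can be observed from the boundary. Let $\Om\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain with outer normal $\nu$, and let
\[
 \Lop_\eps=-\diver\big(A(x/\eps)\nabla\big),\qquad 0<\eps<1 .
\]
Throughout, $A$ is a real, symmetric, measurable, $\Z^d$-periodic matrix with eigenvalues in $[\Lambda^{-1},\Lambda]$. Some results require in addition that
\begin{equation}\label{reg}
 \Om\text{ is }C^{1,\alpha}\quad\text{and}\quad A\in C^{\alpha}\qquad\text{for some }\alpha\in(0,1).
\end{equation}
Let $\AN$ be the span of the Dirichlet eigenfunctions of $\Lop_\eps$ with eigenvalues at most $N$. We consider solutions of
\begin{equation}\label{wave}
 (\pt_t^2+\Lop_\eps)u_\eps=0\ \text{ in }\Om\times\R,\qquad u_\eps|_{\pt\Om}=0,\qquad u_\eps(0),\ \pt_tu_\eps(0)\in\AN,
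\end{equation}
and denote their energy by $E_\eps=\frac12\int_\Om\{A(x/\eps)\nabla u_\eps\cdot\overline{\nabla u_\eps}+|\pt_tu_\eps|^2\}\dd x$.

The largest admissible $N$ is governed by the Bloch eigenvalues $\beta_1(\xi)\le\beta_2(\xi)\le\cdots$ of
\[
 L(\xi)=-(\nabla+i\xi)\cdot A(\nabla+i\xi)\quad\text{on }\T^d=\R^d/\Z^d .
\]
These functions are continuous, even, $2\pi\Z^d$-periodic, and real analytic where they are simple \cite{Kato,Ku}. The min-max principle gives
\begin{equation}\label{minmax}
 \Lambda^{-1}\dist(\xi,2\pi\Z^d)^2\le\beta_1(\xi)\le\Lambda\dist(\xi,2\pi\Z^d)^2,\qquad \beta_2(\xi)\ge\pi^2/\Lambda .
\end{equation}
In particular, $0$ is a nondegenerate minimum of $\beta_1$. Hence the \emph{first critical energy}
\[
 \mu_*=\sup\big\{\mu<\min\beta_2:\ \nabla\beta_1(\xi)\ne0\text{ whenever }0<\beta_1(\xi)\le\mu\big\}
\]
is positive. It is the first positive energy at which the group velocity vanishes or the second band begins.

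\begin{theorem}\label{t.main}
Assume \eqref{reg} and let $0<\bar\mu<\mu_*$. There are $\eps_0,T_0,C>0$, depending only on $A$, $\Om$ and $\bar\mu$, such that for
\[
 0<\eps\le\eps_0,\qquad N\le\bar\mu\eps^{-2},\qquad T\ge T_0,
\]
all solutions of \eqref{wave} satisfy
\begin{equation}\label{obs}
 C^{-1}E_\eps\le\frac1T\int_0^T\!\!\int_{\pt\Om}|\nabla u_\eps|^2\dd\sigma\dd t\le CE_\eps .
\end{equation}
\end{theorem}

Lin and Shen \cite{LS} obtained \eqref{obs} for $N\le cT^{-1}\eps^{-1/2}$. Geng, Wang and Wang \cite{GWW} reached $N\le\delta\eps^{-1}$. Huang and Zhuge \cite{HZ} reached $N\le\delta\eps^{-4/3}$, for Lipschitz $A$ and $C^{2,1}$ domains. They record the range $N\le\delta\eps^{-2}$ as an open conjecture, attributed to \cite{LS}. Theorem~\ref{t.main} proves that conjecture under weaker regularity assumptions. In general, even the constant $\mu_*$ cannot be improved.

\begin{theorem}\label{t.sharp}
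Assume \eqref{reg}, and suppose there is no $\xi$ with $\beta_1(\xi)=\beta_2(\xi)=\mu_*$. Let $\bar\mu>\mu_*$ and $N=\bar\mu\eps^{-2}$. For every small $\eps$, \eqref{wave} has a nonzero solution with
\[
 \frac1T\int_0^T\!\!\int_{\pt\Om}|\nabla u_\eps|^2\dd\sigma\dd t\le C\eps(1+T)^2E_\eps\qquad\text{for all }T>0,
\]
where $C$ is independent of $\eps$ and $T$.
\end{theorem}

For example, take $A=\operatorname{diag}(1+\kappa\cos2\pi y_1,1,\dots,1)$ with small $\kappa>0$. The first gap of the operator in $y_1$ has endpoints $\pi^2(1\pm\kappa/2)+O(\kappa^2)$. Separation of variables shows that $\mu_*$ is the lower endpoint and that $\min\beta_2=\pi^2$. So Theorem~\ref{t.sharp} applies, and the exponent $2$ is optimal in every dimension and every $C^{1,\alpha}$ domain. Some hypothesis on touching bands is necessary, since \eqref{obs} holds for all $N$ when $A=I$.

For small $\bar\mu$ we can drop \eqref{reg} and observe only part of the boundary. Let $\Gamma\subset\pt\Om$ be relatively open, and suppose that for some $x_0\in\R^d$
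\begin{equation}\label{mult}
 \elimsup_{\pt\Om\ni x\to x_1}\ (x-x_0)\cdot\nu(x)\le0\qquad\text{for every }x_1\in\pt\Om\setminus\Gamma .
\end{equation}
The choice $\Gamma=\pt\Om$ is always allowed. In a $C^1$ domain, \eqref{mult} is the multiplier condition $\Gamma\supset\{(x-x_0)\cdot\nu>0\}$ of \cite{Lions}. The conormal derivative of $z\in\AN$ is the functional
\[
 \ip{\pt_{\nu_\eps}z}{w}=\int_\Om\big\{A(x/\eps)\nabla z\cdot\nabla w-w\Lop_\eps z\big\}\dd x,\qquad w\in H^1(\R^d).
\]
We measure it at scale $\eps$ by the Hilbert seminorm
\[
 \|g\|_{\eps,\Gamma}=\sup\big\{|\ip gw|:\ w=0\text{ on }\pt\Om\setminus\Gamma,\ \ \eps\|\nabla w\|_{L^2(\R^d)}^2+\eps^{-1}\|w\|_{L^2(\R^d)}^2\le1\big\}.
\]
The trace inequality gives $\|g\|_{\eps,\Gamma}\le C\|g\|_{L^2(\Gamma)}$.

\begin{theorem}\label{t.rough}
Let $\Om$ be Lipschitz, let $A$ be merely measurable, and assume \eqref{mult}. There are $\delta,\eps_0,T_0,C>0$, depending only on $d,\Lambda,\Om,\Gamma$, such that for $\eps\le\eps_0$, $N\le\delta\eps^{-2}$ and $T\ge T_0$, all solutions of \eqref{wave} satisfy
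\begin{equation}\label{obsweak}
 C^{-1}E_\eps\le\frac1T\int_0^T\|\pt_{\nu_\eps}u_\eps\|_{\eps,\Gamma}^2\dd t\le CE_\eps .
\end{equation}
In particular, the lower bound holds with the norm of $L^2(\Gamma)$. Under \eqref{reg}, both bounds hold with $\|\nabla u_\eps\|_{L^2(\Gamma)}$ in place of $\|\pt_{\nu_\eps}u_\eps\|_{\eps,\Gamma}$. The constants then also depend on $\alpha$ and $\|A\|_{C^\alpha}$.
\end{theorem}

Theorems~\ref{t.main} and \ref{t.rough} follow from a pair of stationary estimates.

\begin{theorem}\label{t.stat}
In the setting of Theorem~\ref{t.main}, or of Theorem~\ref{t.rough} with $\bar\mu=\delta$, let $\|\cB z\|$ denote the corresponding boundary norm of $z$. If $\eps\le\eps_0$, $0\le\lambda\le\bar\mu\eps^{-2}$, and $z$ is a finite sum of eigenfunctions, then
\begin{equation}\label{stat}
\begin{aligned}
 \|\cB z\|^2&\le C\big(\|\nabla z\|_{L^2(\Om)}^2+\|(\Lop_\eps-\lambda)z\|_{L^2(\Om)}^2\big),\\
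 \|\nabla z\|_{L^2(\Om)}^2&\le C\big(\|\cB z\|^2+\|(\Lop_\eps-\lambda)z\|_{L^2(\Om)}^2\big).
\end{aligned}
\end{equation}
\end{theorem}

In particular, $\|\cB z\|\simeq s\|z\|_{L^2(\Om)}$ if $z$ is spanned by eigenfunctions whose eigenvalues $\lambda_k\le\bar\mu\eps^{-2}$ satisfy $|\sqrt{\lambda_k}-s|\le\rho_0$, for a small fixed $\rho_0$. This extends the cluster estimate of \cite[Theorem 1.2]{HZ} to the same range.

We do not determine the exact cutoff when the first two bands touch at energy $\mu_*$, and we do not treat the endpoint $\bar\mu=\mu_*$. In Lipschitz domains we prove the upper bound only in the weaker norm of \eqref{obsweak}.

\subsection*{Techniques in the proofs}
The earlier arguments compare $z$ with a solution of a homogenized problem, and the error in that comparison limits the frequency. We work with $z$ itself.

\subsubsection*{Lattice translations}
Translations by $\eps\Z^d$ commute with $\Lop_\eps$. Kenig and Shen \cite{KS} used this to replace the derivative in the Rellich identity by a difference. At positive frequency the quadratic form in their identity is indefinite. To get around this we use all multiples of one translation. Inward translates of a localized solution satisfy the Dirichlet condition, so its autocorrelation for the form of $\Lop_\eps-\lambda$ can be computed. This even sequence has a corner at the origin, whose size is a momentum flux. On the Fourier side the corner is seen at frequencies of order $1/\eps$, where the form is positive. This identifies the flux with the squared norm of the conormal derivative.

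\subsubsection*{Boundary layers and Jensen's inequality}
The Floquet transform of a function supported in a half-space is holomorphic in the normal quasimomentum. The Bloch resolvent is singular, but its logarithm is integrable along every line. Jensen's inequality then bounds the solution near the boundary by its Cauchy data, for rational and irrational normals alike. The model here is Szeg\H{o}'s theorem in the half-space form of Helson and Lowdenslager \cite{HL}.

\subsubsection*{Multipliers adapted to the first band}
To reach $\mu_*$ we combine translations in all lattice directions. The lower bound uses a positive commutator built from the group velocity, as in Mourre theory for periodic operators \cite{Mou,GN}.

\subsection*{Literature}
For fixed coefficients, boundary observability goes back to \cite{Lions,BLR}, and two-sided bounds for normal derivatives of eigenfunctions are in \cite{HT}. Avellaneda, Bardos and Rauch \cite{ABR} showed that uniformity in $\eps$ can fail without a spectral cutoff. For an oscillating density, the order $\eps^{-2}$ was reached by Castro \cite{Ca} in one dimension (see also \cite{CZ}), and by Lebeau \cite{Le} for interior observation in higher dimensions. Vanishing group velocity is also the known obstruction for discretized wave equations \cite{Zu}.

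For $\Lop_\eps$, Kenig, Lin and Shen \cite{KLS} proved two-sided eigenfunction estimates for $\lambda\le\delta\eps^{-1}$. The paper \cite{GWW} announces a sequel on the range beyond $\eps^{-1}$, which we have not seen. Translations along a cone of directions are a classical tool in Lipschitz domains; see \cite{Sa}.

\subsection*{Notation}
For functions on $\R^d$, $\|\cdot\|$ is the $L^2$ norm, and $H^{\pm1}=H^{\pm1}(\R^d)$. Constants never depend on $\eps$, $\lambda$ or the solution. We write $\tau_mw(y)=w(y+m)$, and use $\|(\tau_m-1)w\|\le|m|\|\nabla w\|$ freely.

\subsection*{Outline of the paper}
Section~\ref{s.red} reduces the wave estimates to Theorem~\ref{t.stat} and rescales the problem. Section~\ref{s.rough} treats rough media. Section~\ref{s.layer} proves the boundary layer estimate and completes Theorem~\ref{t.rough}. Section~\ref{s.sharp} proves Theorems~\ref{t.main} and \ref{t.sharp}. A local trace estimate is given in the appendix.

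\section{Reduction to stationary estimates}\label{s.red}

\subsection{From stationary estimates to waves}
The following argument is that of \cite{BZ,Mi}.

\begin{proof}[Proof that Theorem~\ref{t.stat} implies Theorems~\ref{t.main} and \ref{t.rough}]
If $z\in\AN$ and $\lambda>N$, then $\|(\Lop_\eps-N)z\|_{L^2}\le\|(\Lop_\eps-\lambda)z\|_{L^2}$. So on $\AN$ the estimates \eqref{stat} hold for all $\lambda\ge0$.

Let $T\ge1$ and $\chi(t)=\chi_0(t/T)$, where $\chi_0\in C_c^\infty(\R)$ is real and nonzero. The function
\[
 (\pt_t^2+\Lop_\eps)(\chi u_\eps)=2\chi'\pt_tu_\eps+\chi''u_\eps
\]
has squared norm at most $CE_\eps/T$ in $L^2(\Om\times\R)$. Apply \eqref{stat} with $\lambda=s^2$ to the time Fourier transform of $\chi u_\eps$ at frequency $s$, and integrate in $s$. By Plancherel's theorem, each of
\[
 \int\chi^2\|\cB u_\eps\|^2\dd t,\qquad\int\chi^2\|\Lop_\eps^{1/2}u_\eps\|_{L^2}^2\dd t
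\]
is bounded by $C$ times the other, plus $CE_\eps/T$. Testing the wave equation with $\chi^2\overline{u_\eps}$ shows that the second integral equals $TE_\eps\int\chi_0^2+O(E_\eps)$. Take $\chi_0=1$ on $[0,1]$ for the upper bound. Take $\chi_0\in C_c^\infty(0,1)$ and $T$ large for the lower bound.
\end{proof}

\subsection{Rescaling}
It suffices to prove \eqref{stat} for real $z$. Put
\[
 D=\eps^{-1}\Om,\quad L=\Lop_1,\quad\mu=\eps^2\lambda\in[0,\bar\mu],\quad u(y)=\eps^{-1}z(\eps y),\quad f=(L-\mu)u\ \text{ in }D,
\]
and extend $u$ and $f$ by zero. Let $D_s=\{y\in D:\dist(y,\pt D)<s\}$ and
\[
 q(v,w)=\int_{\R^d}(A\nabla v\cdot\nabla w-\mu vw).
\]
On the whole space we have
\begin{equation}\label{eq}
 (L-\mu)u=f+g,\qquad\text{that is,}\qquad q(u,w)=\ip{f+g}{w}\quad(w\in H^1),
\end{equation}
where $g\in H^{-1}$ is the conormal derivative of $u$. It annihilates every $w$ with zero trace on $\pt D$. Under \eqref{reg}, Schauder theory gives $u\in C^1(\overline D)$, and $g=\nu\cdot A\nabla u\,\mathrm d\sigma$. Set
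\[
 R^2=\|\nabla u\|^2+\eps^{-2}\|f\|^2 .
\]
Poincar\'e's inequality and \eqref{eq} with $w=u$ give
\begin{equation}\label{basic}
 \eps\|u\|\le C\|\nabla u\|,\qquad\sqrt\mu\,\|u\|\le CR .
\end{equation}
Let $\|g\|_\Gamma$ be the norm of $g$ as a functional on the $H^1$ functions that vanish on $\eps^{-1}(\pt\Om\setminus\Gamma)$. Thus $\|g\|_\Gamma\le\|g\|_{H^{-1}}$. After division by $\eps^{d-1}$, the estimates \eqref{stat} become
\begin{equation}\label{goal}
 \|\cB u\|^2\le C\eps R^2,\qquad\eps\|\nabla u\|^2\le C\big(\|\cB u\|^2+\eps^{-1}\|f\|^2\big).
\end{equation}
Here $\|\cB u\|$ is either $\|g\|_\Gamma$, or the $L^2$ norm of $\nabla u$ on $\pt D$ or on $\eps^{-1}\Gamma$.

\subsection{Lattice translations}
A \emph{slow cutoff} is a function $\phi(y)=\phi_0(\eps y)$ with real $\phi_0\in C_c^\infty(\R^d)$. We say that it is \emph{attached} to a ball $B$ if $\supp\phi_0\subset B$.

\begin{lemma}\label{l.trans}
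Let $\phi$ be a slow cutoff and $v=\phi u$. Then $\|\nabla v\|\le CR$ and $(L-\mu)v=\phi g+F$, where
\begin{equation}\label{F}
 \ip Fw=\int\phi fw+\int A\nabla\phi\cdot(u\nabla w-w\nabla u).
\end{equation}
For all $m\in\Z^d$ and $w\in H^1$,
\begin{gather}
 |\ip F{(\tau_m-1)w}|\le C|m|\,\eps R\,\|\nabla w\|,\label{Fdiff}\\
 q(v,\tau_mv)=q(v,\tau_{-m}v)=\ip{F+\phi g}{\tau_{-m}v}.\label{auto}
\end{gather}
The constants depend on $\phi_0$.
\end{lemma}

\begin{proof}
The first assertions follow from \eqref{basic} and the product rule. Write $F=F_0-\diver F_1$, with $F_0=\phi f-A\nabla\phi\cdot\nabla u$ and $F_1=uA\nabla\phi$. Then $\|F_0\|\le C\eps R$. Since $A$ is periodic,
\[
 \|(\tau_{-m}-1)F_1\|\le C|m|\,\|\nabla(u\nabla\phi)\|\le C|m|\eps R .
\]
These two bounds give \eqref{Fdiff}. Finally, \eqref{auto} holds because $q$ is symmetric and invariant under $\tau_m$.
\end{proof}

Suppose that $P=\sum_m p_m\tau_m$ has rapidly decreasing coefficients with sum zero. Then $P=\sum p_m(\tau_m-1)$, so \eqref{Fdiff} gives
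\begin{equation}\label{Peq}
 \|(L-\mu)Pv-P(\phi g)\|_{H^{-1}}=\|PF\|_{H^{-1}}\le C\eps R .
\end{equation}

\section{A uniform bound below \texorpdfstring{$\delta\eps^{-2}$}{the small cutoff} in rough media}\label{s.rough}

In this section $\Om$ is Lipschitz, $A$ is measurable, and
\[
 \eta=(\eps+\mu)^{1/2}
\]
is small.

\subsection{The flux in a lattice direction}
Let $B$ be a ball of radius $r$ and let $m\in\Z^d\setminus\{0\}$. We call $(B,m)$ \emph{adapted} if, for some $\kappa>0$, we have $m\cdot\nu\le-\kappa$ a.e.\ on $\pt\Om\cap3B$. The condition is vacuous if $3B\subset\Om$.

Since $\nabla\mathbf 1_\Om=-\nu\,\mathrm d\sigma$, the function $\mathbf 1_\Om$ is then nondecreasing in $3B$ along every vector within distance $\kappa$ of $m$. Every boundary point is a limit of both interior and exterior points. It follows that
\begin{gather}
 (\Om\cap B)+tm\subset\Om\ \text{ up to a null set},\qquad0\le t|m|\le2r,\label{G1}\\
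 |x+tm-x'|\ge\kappa|t|,\qquad x,x'\in\pt\Om\cap B,\quad t\in\R.\label{G2}
\end{gather}

\begin{lemma}\label{l.flux}
Let $(B,m)$ be adapted, let $\phi$ be attached to $B$, and put $v=\phi u$ and $\tau=\tau_m$. Define the flux
\[
 \cF=\tfrac12\ip F{\tau v-\tau^{-1}v}.
\]
Then $|\cF|\le C\eps R^2$ and $\|\nabla(\tau-1)v\|\le C\eta R$. If $\mu|m|^2\le1/(2\Lambda)$, then also
\begin{equation}\label{flux}
 c\|\phi g\|_{H^{-1}}^2-C\eta\eps R^2\le\cF\le C\|\phi g\|_{H^{-1}}^2+C\eta\eps R^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Psi(j)=\ip F{\tau^{-j}v}$ for $j\in\Z$, so that $2\cF=\Psi(-1)-\Psi(1)$. For $j\ge0$ we have $\ip{\phi g}{\tau^{-j}v}=0$. Indeed, if $\eps j|m|\le2r$, then $\tau^{-j}v\in H_0^1(D)$ by \eqref{G1}; otherwise $\phi\,\tau^{-j}v=0$. Thus \eqref{auto} gives
\begin{equation}\label{corner}
 q(v,\tau^jv)=\Psi(|j|),\qquad j\in\Z .
\end{equation}
By \eqref{Fdiff}, $|\Psi(j+1)-\Psi(j)|\le C\eps R^2$. This bounds $\cF$, and it also gives
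\[
 \Lambda^{-1}\|\nabla(\tau-1)v\|^2\le2\Psi(0)-2\Psi(1)+\mu\|(\tau-1)v\|^2\le C\eta^2R^2 .
\]
Now apply \eqref{Fdiff} to $w=\tau^{-j-1}(\tau-1)v$. We find that all second differences of $\Psi$ are $O(\eta\eps R^2)$. Consequently
\begin{equation}\label{linear}
 \Psi(j)-\Psi(0)=-j\cF+O(j^2\eta\eps R^2),\qquad j\ge0 .
\end{equation}

Fix a smooth, even, $2\pi$-periodic function $p\ge0$ that vanishes on $[-1,1]$ and is not identically zero. Write $p=\sum p_je^{ij\theta}$ and $p^2=\sum\omega_je^{ij\theta}$, and let $P=\sum p_j\tau^j$. Since $\sum\omega_j=0$, the identities \eqref{corner} and \eqref{linear} yield
\begin{equation}\label{qP}
 q(Pv,Pv)=\sum_j\omega_j\big(\Psi(|j|)-\Psi(0)\big)=c_p\cF+O(\eta\eps R^2).
\end{equation}
Here $c_p=-\sum|j|\omega_j$. From $p^2=-\sum\omega_j(1-\cos j\theta)$ and Fej\'er's integral we get
\[
 c_p=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{p(\theta)^2}{1-\cos\theta}\dd\theta>0 .
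\]

The Fourier transform of $Pv$ is supported in $\{|m\cdot\xi|\ge1\}$, so $\|Pv\|\le|m|\|\nabla Pv\|$. By the assumption on $\mu$,
\[
 q(Pv,Pv)\simeq\|Pv\|_{H^1}^2\simeq\|(L-\mu)Pv\|_{H^{-1}}^2 .
\]
In view of \eqref{Peq} and \eqref{qP}, it remains to show that $\|P(\phi g)\|_{H^{-1}}\simeq\|\phi g\|_{H^{-1}}$.

The operator $P$ is bounded on $H^{-1}$. For the converse, note that by \eqref{G2} the support of $\tau^j(\phi g)$, $j\ne0$, is at distance at least $\kappa$ from the support of $\phi g$. So there is a cutoff $\vartheta$ with $\|\vartheta\|_{W^{1,\infty}}\le C$ and $\vartheta P(\phi g)=p_0\,\phi g$. Since $p_0>0$, the proof is complete.
\end{proof}

\subsection{Summation of the fluxes}

\begin{proposition}\label{p.rough}
Assume \eqref{mult}. If $\eta$ is small enough in terms of $d,\Lambda,\Om,\Gamma$, then
\[
 \|g\|_{H^{-1}}^2\le C\eps R^2,\qquad\eps\|\nabla u\|^2\le C\big(\|g\|_\Gamma^2+\eps^{-1}\|f\|^2\big).
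\]
\end{proposition}

\begin{proof}
For $x_1\in\pt\Om$, let $\mathcal C(x_1)$ be the set of $a\in\R^d$ with $\elimsup_{x\to x_1}a\cdot\nu(x)<0$. This is an open convex cone, and it is nonempty because $\Om$ is Lipschitz. For $x_1\in\Om$ put $\mathcal C(x_1)=\R^d$. Each nonzero lattice vector in $\mathcal C(x_1)$ is adapted to all small balls centered at $x_1$.

\emph{Step 1: the upper bound.} Cover $\overline\Om$ by finitely many balls $B_i$ with adapted vectors $m_i$, and take a partition of unity by slow cutoffs $\phi_i$ attached to them. Lemma~\ref{l.flux} gives $\|g\|_{H^{-1}}^2\le C\eps R^2$.

Given $m\in\Z^d$, both $Mm_i$ and $Mm_i+m$ are adapted to $B_i$ for a large integer $M$. Applying Lemma~\ref{l.flux} to both vectors and summing in $i$, we obtain
\begin{equation}\label{slow}
 \|\nabla(\tau_m-1)u\|\le C_m\eta R .
\end{equation}

\emph{Step 2: cell averages.} Let $U=\int_{[0,1]^d}u(\cdot+y)\dd y$. Then $\|\nabla U\|\le\|\nabla u\|$ and $\|U-u\|_{H^1}\le CR$. We claim that
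\begin{equation}\label{avg}
 \|(\tau_m-1)u-m\cdot\nabla U\|\le C_m\eta R,\qquad m\in\Z^d .
\end{equation}
If $m$ is a coordinate vector, then $m\cdot\nabla U$ is an average of translates of $(\tau_m-1)u$ over a face of the cube, and \eqref{slow} applies. The general case follows by additivity, because $\|(\tau_m-1)(\tau_{m'}-1)u\|\le C_{m,m'}\eta R$.

Testing \eqref{eq} with $U-u$, and using \eqref{basic} and Step 1, we also get
\begin{equation}\label{energy}
 \int A\nabla u\cdot\nabla U=\int A\nabla u\cdot\nabla u+O(\eta R^2).
\end{equation}

\emph{Step 3: an interior formula for the flux.} Use the notation of Lemma~\ref{l.flux}, and put $b=\nabla(\phi\,\tau\phi)$. Insert $w=\tau v$ and $w=\tau^{-1}v$ in the second integral of \eqref{F}, and translate the latter integrand by $m$. The two terms $u\,\tau u\,A\nabla\phi\cdot\nabla\tau\phi$ cancel, leaving
\[
 2\cF=\int\phi f(\tau v-\tau^{-1}v)+\int Ab\cdot(u\nabla\tau u-\tau u\nabla u).
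\]
After one more translation, the last integral equals
\[
 -\int A\nabla u\cdot\big\{b\,(\tau u-\tau^{-1}u)+(b-\tau^{-1}b)\,\tau^{-1}u\big\}.
\]
We have $b=\nabla\phi^2+O(\eps^2)$ and $b-\tau^{-1}b=\nabla(m\cdot\nabla\phi^2)+O(\eps^3)$. Hence \eqref{avg} and \eqref{basic} give
\begin{equation}\label{interior}
 \cF=-\int A\nabla u\cdot\Big\{(m\cdot\nabla U)\nabla\phi^2+\tfrac12u\nabla(m\cdot\nabla\phi^2)\Big\}+O\big(\|f\|R+\eta\eps R^2\big).
\end{equation}
The main term is linear in the vector field $\phi^2m$.

\emph{Step 4: the lower bound.} Fix a smooth field $h_1$ with $h_1\cdot\nu\le-c$ a.e.\ on $\pt\Om$. Let $h=x-x_0+\theta h_1$, where $\theta>0$ will be small. By \eqref{mult}, $h(x_1)\in\mathcal C(x_1)$ for every $x_1\in\pt\Om\setminus\Gamma$. We claim that there is a finite decomposition
\begin{equation}\label{decomp}
 h(\eps y)=\sum_is_i\,\phi_i(y)^2m_i\quad\text{on }D,\qquad s_i=\pm1,
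\end{equation}
in which $\phi_i$ is attached to $B_i$, the pair $(B_i,m_i)$ is adapted, and $B_i\cap\pt\Om\subset\Gamma$ whenever $s_i=-1$.

To see this, choose at each $x_1\in\overline\Om$ a basis of $\R^d$ made of lattice vectors in $\mathcal C(x_1)$. If $x_1\in\pt\Om\setminus\Gamma$, choose it so that the coordinates of $h$ are positive near $x_1$. They are then squares of smooth functions. Any other $x_1$ has a neighborhood that meets $\pt\Om$ only in $\Gamma$, and there we write each coordinate as a difference of two positive smooth functions. A partition of unity by squares now gives \eqref{decomp}.

Multiply \eqref{interior} by $s_i$ and sum. The field in \eqref{decomp} has gradient $\eps I+O(\theta\eps)$ and second derivatives $O(\theta\eps^2)$. By \eqref{basic} and \eqref{energy},
\[
 -\sum_is_i\cF_i\ge(\Lambda^{-1}-C_1\theta)\,\eps\|\nabla u\|^2-C\big(\|f\|R+\eta\eps R^2\big),
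\]
where $C_1$ does not depend on $\theta$. Fix $\theta=1/(2C_1\Lambda)$.

If $s_i=1$, then $-\cF_i\le C\eta\eps R^2$ by \eqref{flux}. If $s_i=-1$, then $\|\phi_ig\|_{H^{-1}}\le C\|g\|_\Gamma$, and so $\cF_i\le C\|g\|_\Gamma^2+C\eta\eps R^2$. Therefore
\[
 \eps\|\nabla u\|^2\le C\big(\|g\|_\Gamma^2+\|f\|R+\eta\eps R^2\big).
\]
Young's inequality and the smallness of $\eta$ finish the proof.
\end{proof}

Proposition~\ref{p.rough} is \eqref{goal} for the norm $\|g\|_\Gamma$. This proves \eqref{obsweak}.

\section{Boundary layer estimates}\label{s.layer}

In this section we assume that
\begin{equation}\label{line}
 \text{every straight line in $\R^d$ meets the open set }\ \cU=\{\xi:\beta_1(\xi)>\bar\mu\}.
\end{equation}
By periodicity and compactness, there are then $\ell,c_0>0$ such that every segment of length $2\ell$ contains a point where $\beta_1\ge\bar\mu+c_0$. The constants in this section depend on the Bloch spectrum only through $\bar\mu$, $\ell$ and $c_0$.

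\begin{lemma}\label{l.line}
Condition \eqref{line} holds if $\bar\mu<\mu_*$. It also holds if $\bar\mu\le1/(2\Lambda)$, with $\ell=1$ and $c_0=1/(2\Lambda)$.
\end{lemma}

\begin{proof}
Let $\bar\mu<\mu_*$ and $K=\{\beta_1\le\bar\mu\}$. The flow of $-\nabla\beta_1$ preserves $K$, and its only stationary points in $K$ are the points of $2\pi\Z^d$. After a fixed time it maps $K$ continuously into the disjoint unit balls around these points. It moves each point a bounded distance. Hence connected subsets of $K$ are bounded, and $K$ contains no line.

For the second assertion, let $\xi\in[-\pi,\pi]^d$ and $|n|=1$. One of the points $\xi\pm n$ has distance at least $1$ from $2\pi\Z^d$, and \eqref{minmax} applies.
\end{proof}

\subsection{An estimate in a half-space}
For compactly supported $V\in L^2(\R^d)$ and $\zeta\in\mathbb C^d$, the Floquet transform is
\[
 \widetilde V(\zeta)(y)=\sum_{m\in\Z^d}e^{-i\zeta\cdot(y+m)}V(y+m)\in L^2(\T^d).
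\]
It is entire in $\zeta$, and its norm is $2\pi\Z^d$-periodic. It turns $\nabla$ into $\nabla+i\zeta$, and $\tau_m$ into multiplication by $e^{i\zeta\cdot m}$. Parseval's identity reads
\begin{equation}\label{pars}
 \fint_{[-\pi,\pi]^d}\|\widetilde V(\xi-i\gamma n)\|_{L^2(\T^d)}^2\dd\xi=\|e^{-\gamma n\cdot y}V\|^2,\qquad\gamma\in\R,\ n\in\R^d .
\end{equation}
At $\gamma=0$ the transform extends to all of $L^2(\R^d)$.

\begin{lemma}\label{l.half}
Assume \eqref{line}. There are $\gamma_0\in(0,1)$, $k_0\ge1$ and $C$ with the following property. Let $\varrho(y)=n\cdot y-a$ with $|n|=1$ and $a\in\R$. Let $v\in H^1$ and $G=(G_0,G_1)\in L^2$ have compact support, and suppose that
\[
 \supp v\subset\{\varrho\ge0\},\qquad(L-\mu)v=G_0-\diver G_1,\qquad0\le\mu\le\bar\mu .
\]
Then, for $0<\gamma\le\gamma_0$,
\[
 \|e^{-2\gamma\varrho}(v,\nabla v)\|\le C\gamma^{-k_0}\|e^{-\gamma\varrho}G\| .
\]
\end{lemma}

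\begin{proof}
\emph{Step 1: the resolvent along a line.} Let $\cT(\zeta)=L(\zeta)-\mu$, acting from $H^1(\T^d)$ to $H^{-1}(\T^d)$. Let $\Pi$ be $M$ times the projection onto the Fourier modes $|k|\le M$. For a large fixed $M$, the operator $\cT(\xi)+\Pi$ is uniformly coercive for real $|\xi|\le\pi\sqrt d+\ell+2$.

Fix $\xi\in[-\pi,\pi]^d$. By perturbation, $S(z)=(\cT(\xi+zn)+\Pi)^{-1}$ is bounded and holomorphic in a fixed rectangle $|\operatorname{Re}z|<\ell+2$, $|\operatorname{Im}z|<2\gamma_0$. Let $\Delta(z)$ be the determinant of $I-\Pi S(z)$ on the range of $\Pi$. Since $\cT=(I-\Pi S)(\cT+\Pi)$, Cramer's rule gives
\[
 |\Delta(z)|\le C,\qquad\|\cT(\xi+zn)^{-1}\|\le C/|\Delta(z)| .
\]
At some $t_1\in[-\ell,\ell]$ we have $\beta_1(\xi+t_1n)\ge\mu+c_0$. There $(I-\Pi S)^{-1}=I+\Pi\cT^{-1}$ is uniformly bounded, so $|\Delta(t_1)|\ge c$.

Jensen's formula bounds the number of zeros of $\Delta$ in any smaller rectangle. Dividing them out and applying Harnack's inequality, we obtain
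\[
 |\Delta(z)|\ge c\prod_{j=1}^J|z-z_j|\qquad\text{for }0\le\operatorname{Re}z\le1,\ |\operatorname{Im}z|\le\gamma_0,
\]
where $J\le J_0$ for a fixed $J_0\ge1$. With $k_0=2J_0$, H\"older's inequality gives
\[
 \int_0^1|\Delta(t-i\gamma)|^{-1/k_0}\dd t\le C,\qquad0\le\gamma\le\gamma_0 .
\]

Put $V=(v,\nabla v)$. The equation becomes $\cT(\zeta)\tilde v=\widetilde G_0-(\nabla+i\zeta)\cdot\widetilde G_1$. Use the periodicity of the norms on each unit interval of $t$. For every real $\xi$ we obtain a measurable function $W\ge1$ such that, for a.e.\ $t\in\R$ and all $j\in\Z$,
\begin{equation}\label{W}
 \|\widetilde V(\xi+tn-i\gamma n)\|\le W(t)\,\|\widetilde G(\xi+tn-i\gamma n)\|,\qquad\int_j^{j+1}W^{1/k_0}\dd t\le C .
\end{equation}

\emph{Step 2: Jensen's inequality.} By the support condition, the entire function $z\mapsto e^{iaz}\widetilde V(\xi+zn)$ is bounded in the lower half-plane. The logarithm of its norm is subharmonic. So its value at $-2i\gamma$ is at most its Poisson integral over the line $\operatorname{Im}z=-\gamma$, with kernel $K_\gamma(t)=\gamma/(\pi(t^2+\gamma^2))$.

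By concavity of the logarithm and \eqref{W},
\[
 \int K_\gamma\log W\le k_0\log\int K_\gamma W^{1/k_0}\le k_0\log(C/\gamma).
\]
Using concavity once more for the term with $\widetilde G$, we arrive at
\[
 e^{4\gamma a}\|\widetilde V(\xi-2i\gamma n)\|^2\le C\gamma^{-2k_0}e^{2\gamma a}\int K_\gamma(t)\,\|\widetilde G(\xi+tn-i\gamma n)\|^2\dd t .
\]
Average over $\xi\in[-\pi,\pi]^d$, and use periodicity and \eqref{pars}.
\end{proof}

\subsection{Curved boundaries}
From now on we write
\[
 \cX^2=\|g\|_{H^{-1}}^2+\eps R^2 .
\]

\begin{proposition}\label{p.layer}
Assume \eqref{reg} and \eqref{line}. There are $k$ and $C$ such that, for small $\eps$,
\begin{gather}
 \|u\|_{H^1(D_s)}\le Cs^k\cX\qquad\text{for all }s\ge1,\label{layer}\\
 \|\nabla u\|_{L^2(\pt D)}\le C\cX.\label{trace}
\end{gather}
\end{proposition}

\begin{proof}
Write $f+g=G_0-\diver G_1$ with $\|G\|\le C\cX$. The distribution $f+g$ is supported in $\overline D$. After multiplying it by a cutoff, we may therefore assume that $G$ is supported within distance $1$ of $D$.

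Let $r=\eps^{-\alpha/(1+\alpha)}$, and let $\{y_i\}$ be a maximal $r$-separated subset of $\pt D$. Within distance $12r$ of $y_i$, the boundary deviates from its tangent plane by at most $C\eps^\alpha r^{1+\alpha}=C$. So there are affine functions $\varrho_i$ with unit gradient such that
\[
 \dist(y,\pt D)\le\varrho_i(y)\le\dist(y,\pt D)+C,\qquad y\in D\cap B(y_i,4r).
\]
Choose $\vartheta_i\in C_c^\infty(B(y_i,3r))$ equal to $1$ on $B(y_i,2r)$, with $0\le\vartheta_i\le1$ and $|\nabla\vartheta_i|\le C/r$. Then $(L-\mu)(\vartheta_iu)=G_0^i-\diver G_1^i$, where
\[
 G_0^i=\vartheta_iG_0+\nabla\vartheta_i\cdot(G_1-A\nabla u),\qquad G_1^i=\vartheta_iG_1+uA\nabla\vartheta_i .
\]
Note that $\varrho_i\ge-1$ on the support of $G^i$. Put
\[
 X(\gamma)=\|e^{-\gamma\dist(\cdot,\pt D)}(u,\nabla u)\|_{L^2(D)} .
\]
Apply Lemma~\ref{l.half} to each $\vartheta_iu$ and sum the squares. The balls $B(y_i,2r)$ cover $D_r$, and the balls $B(y_i,3r)$ have bounded overlap. The region $D\setminus D_r$ contributes at most $e^{-\gamma r}X(\gamma)\le(\gamma r)^{-1}X(\gamma)$ to $X(2\gamma)$. Hence
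\[
 X(2\gamma)\le C\gamma^{-k_0}\big(\cX+r^{-1}X(\gamma)\big),\qquad0<\gamma\le\gamma_0 .
\]
Iterate this $J$ times, where $J=J(\alpha)$ is such that $r^{-J}\le\eps^{3/2}$. By \eqref{basic}, $X(0)\le C\eps^{-3/2}\cX$. We conclude that $X(\gamma)\le C\gamma^{-Jk_0}\cX$, and $\gamma=\gamma_0/s$ gives \eqref{layer}.

Finally, \eqref{trace} follows from \eqref{layer} and Lemma~\ref{l.local}, since $Lu=\mu u+f$ in $D$.
\end{proof}

Assume \eqref{reg}, and take $\bar\mu=\delta\le1/(2\Lambda)$ small. Propositions~\ref{p.rough} and \ref{p.layer} give $\|\nabla u\|_{L^2(\pt D)}^2\le C\eps R^2$. Moreover, $\|g\|_\Gamma\le C\|\nabla u\|_{L^2(\eps^{-1}\Gamma)}$. So \eqref{goal} holds for the $L^2$ norm as well, and the proof of Theorem~\ref{t.rough} is complete.

\section{The sharp spectral cutoff}\label{s.sharp}

We assume \eqref{reg} throughout this section. For a smooth periodic function $a(\xi)=\sum a_me^{im\cdot\xi}$, put $P_a=\sum a_m\tau_m$. This operator multiplies the Floquet transform by $a(\xi)$.

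\subsection{The upper bound}
We first show that a distribution carried by a nearly flat surface is controlled by its quasimomenta in $\cU$.

\begin{lemma}\label{l.unc}
Assume \eqref{line}. There are $\kappa_0\in(0,1)$, $C>0$, and a smooth, real, even, periodic function $p$ supported in $\cU$, with the following property. If $G\in H^{-1}$ is supported in a compact subset $\Sigma$ of a Lipschitz graph of slope at most $\kappa_0$, in any orientation, then
\[
 \|G\|_{H^{-1}}\le C\|P_pG\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
Fix a unit vector $n$, and let $Z_n=\{m\in\Z^d:|m\cdot n|\le2\}$. We claim that the sequences $(a_m)_{m\in Z_n}$, for smooth periodic $a$ supported in $\cU$, are dense in $\ell^1(Z_n)$.

Let $(c_m)_{m\in Z_n}$ be a bounded sequence that annihilates them. For any smooth periodic $a$, its pairing with $a(\cdot+tn)$ is
\[
 \sum_{m\in Z_n}c_ma_me^{itm\cdot n},
\]
which is an entire function of $t$. By \eqref{line}, every point of the torus has a neighborhood whose translate by $-tn$ lies in $\cU$ for all $t$ in some interval. If $a$ is supported in such a neighborhood, the entire function vanishes on that interval, hence also at $t=0$. A partition of unity shows that $c=0$. The claim follows from the Hahn--Banach theorem.

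Let $\theta>0$. By the claim and dominated convergence, there are $a$ supported in $\cU$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{approx}
 \sum_{|m\cdot n'|\le2+\kappa|m|}|a_m-\delta_{m0}|\le\theta\qquad\text{whenever }|n'-n|\le\kappa .
\end{equation}
By compactness of the sphere, finitely many such $a$ serve all directions. Let $\kappa_0$ be the least of the corresponding $\kappa$, and choose $p$ equal to $1$ on their supports. We can take $p$ even because $\cU=-\cU$.

Suppose that $\Sigma$ lies in a graph over $n'^\perp$, and take $a$ satisfying \eqref{approx} for $n'$. Let $\vartheta$ equal $1$ near $\Sigma$ and be supported within distance $1$ of $\Sigma$. We can arrange that multiplication by $\vartheta$ has norm at most an absolute constant $C_2$ on $H^{-1}$.

If $\vartheta\tau_mG\ne0$, then $m$ lies within distance $1$ of $\Sigma-\Sigma$, and therefore $|m\cdot n'|\le2+\kappa_0|m|$. With $\theta=1/(2C_2)$, \eqref{approx} gives
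\[
 \|G-\vartheta P_aG\|_{H^{-1}}\le\tfrac12\|G\|_{H^{-1}} .
\]
Since $P_a=P_aP_p$, the lemma follows.
\end{proof}

\begin{proposition}\label{p.upper}
Under \eqref{line}, we have $\|\nabla u\|_{L^2(\pt D)}^2\le C\eps R^2$ for small $\eps$.
\end{proposition}

\begin{proof}
Let $0<\kappa\le\kappa_0$. In this proof, constants depend on $\kappa$ only when written $C_\kappa$. Cover $\pt\Om$ by small balls $B_i$ centered on $\pt\Om$, such that in $4B_i$ the domain is the region above a graph of slope at most $\kappa$, with upward direction $n_i$. We may assume that the overlap of the balls $4B_i$ is bounded independently of $\kappa$.

Take slow cutoffs $0\le\phi_i\le1$ attached to $B_i$, with $\sum\phi_i=1$ near $\pt D$. Put $v_i=\phi_iu$ and $B_i'=\eps^{-1}B_i$. For $\eps$ small in terms of $\kappa$, bounded overlap gives $\|g\|_{H^{-1}}^2\le C\sum_i\|\phi_ig\|_{H^{-1}}^2$.

Let $P=P_p$ be as in Lemma~\ref{l.unc}. On $\supp p$ we have $\beta_1\ge\bar\mu+c$. By Parseval's identity, $\|Pv_i\|_{H^1}^2\le Cq(Pv_i,Pv_i)$. Also $p(0)=0$, so \eqref{Peq} applies. Together with Lemma~\ref{l.unc}, this yields
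\begin{equation}\label{gq}
 \|g\|_{H^{-1}}^2\le C\sum_iq(Pv_i,Pv_i)+C_\kappa\eps^2R^2 .
\end{equation}
Writing $p^2=\sum\omega_me^{im\cdot\xi}$, we have
\[
 q(Pv_i,Pv_i)=\sum_{m\ne0}\omega_m\big\{q(v_i,\tau_mv_i)-q(v_i,v_i)\big\}.
\]
For given $m$ and $i$, choose $m'=\pm m$ so that $m'\cdot n_i\ge0$. Since $v_i$ has zero trace, \eqref{Fdiff} and \eqref{auto} give
\[
 |q(v_i,\tau_mv_i)-q(v_i,v_i)|\le C_\kappa|m|\eps R^2+|\ip{\phi_ig}{\tau_{-m'}v_i}| .
\]

Suppose that $y\in\pt D\cap B_i'$ and $v_i(y-m')\ne0$. Then $y-m'$ lies above the graph, at height at most $\kappa|m|$. Integrating $\nabla u$ along the vertical segment from the graph to $y-m'$, we get
\[
 \int_{\pt D\cap B_i'}|\tau_{-m'}v_i|^2\dd\sigma\le C\kappa|m|\int_{D_{|m|}\cap4B_i'}|\nabla u|^2 .
\]
By the Cauchy--Schwarz inequality, bounded overlap and Proposition~\ref{p.layer},
\[
 \sum_i|\ip{\phi_ig}{\tau_{-m'}v_i}|\le C(\kappa|m|)^{1/2}\|\nabla u\|_{L^2(\pt D)}\|\nabla u\|_{L^2(D_{|m|})}\le C\kappa^{1/2}|m|^{k+1/2}\cX^2 .
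\]
The coefficients $\omega_m$ decrease rapidly, so \eqref{gq} gives
\[
 \cX^2\le C_\kappa\eps R^2+C\kappa^{1/2}\cX^2 .
\]
Fix $\kappa$ small enough to absorb the last term, and apply \eqref{trace}.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{p.lower}
If $\bar\mu<\mu_*$ and $\eps$ is small, then $\eps\|\nabla u\|^2\le C(\|g\|_{H^{-1}}^2+\eps^{-1}\|f\|^2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: positivity on the fibers.} Fix $\mu'\in(\bar\mu,\mu_*)$, and let $K'=\{\xi\in[-\pi,\pi]^d:\beta_1(\xi)\le\mu'\}$. On $K'$ we have $|\nabla\beta_1|\ge c|\xi|$, since the only critical point there is the nondegenerate minimum at $0$.

Extend $\nabla\beta_1$ from a neighborhood of $K'$ to a smooth, odd, periodic field, and approximate the extension in $C^1$ by a partial Fourier sum. Both fields vanish at $0$. We thus obtain a finite sum
\[
 \mathbf b(\xi)=\sum_mb_m\sin(m\cdot\xi),\quad b_m\in\R^d,\qquad\text{with}\quad\mathbf b\cdot\nabla\beta_1\ge c|\xi|^2\ \text{ on }K'.
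\]
Let $\mathfrak a_\xi(w)=\int_{\T^d}A(\nabla+i\xi)w\cdot\overline{(\nabla+i\xi)w}$. We claim that, for all $\xi\in[-\pi,\pi]^d$ and $w\in H^1(\T^d)$,
\begin{equation}\label{mourre}
 \mathbf b(\xi)\cdot\nabla_\xi\mathfrak a_\xi(w)\ge c\,\mathfrak a_\xi(w)-C\|(L(\xi)-\mu)w\|_{H^{-1}(\T^d)}^2 .
\end{equation}
Outside $K'$ this is clear, because $L(\xi)-\mu$ is uniformly coercive there.

For $\xi\in K'$, write $w=z\varphi+w^\perp$, where $\varphi$ is a normalized first eigenfunction of $L(\xi)$, $z\in\mathbb C$, and $w^\perp\perp\varphi$. Since $\beta_2\ge\mu_*>\bar\mu$, we have $\|w^\perp\|_{H^1}\le C\|(L(\xi)-\mu)w\|_{H^{-1}}$. First-order perturbation theory gives $(\nabla_\xi\mathfrak a_\xi)(\varphi)=\nabla\beta_1(\xi)$. As $|\mathbf b|\le C|\xi|$, the left side of \eqref{mourre} is at least
\[
 c|\xi|^2|z|^2-C|\xi||z|\,\|w^\perp\|_{H^1}-C\|w^\perp\|_{H^1}^2 .
\]
On the other hand, $\mathfrak a_\xi(w)\le C|\xi|^2|z|^2+C\|w^\perp\|_{H^1}^2$. This proves \eqref{mourre}.

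\emph{Step 2: the multiplier.} Define
\[
 \cM u=\sum_m\big\{(b_m\cdot y)\,\tau_mu-\tau_{-m}\big((b_m\cdot y)u\big)\big\}.
\]
The invariance of $q$ under $\tau_m$ and Parseval's identity give
\[
 q(u,\cM u)=\sum_m\int Ab_m\cdot(\tau_mu\,\nabla u-u\nabla\tau_mu)
 =\fint_{[-\pi,\pi]^d}\mathbf b(\xi)\cdot(\nabla_\xi\mathfrak a_\xi)(\tilde u(\xi))\dd\xi .
\]
For the second equality, use that $b\cdot\nabla_\xi\mathfrak a_\xi(w)=2\operatorname{Im}\int_{\T^d}\bar w\,Ab\cdot(\nabla+i\xi)w$ for $b\in\R^d$. Integrating \eqref{mourre} and using \eqref{eq}, we obtain
\begin{equation}\label{virial}
 c\|\nabla u\|^2\le\ip{f+g}{\cM u}+C\|f+g\|_{H^{-1}}^2 .
\end{equation}

Now $\cM u=\sum_m\{(b_m\cdot y)(\tau_m-\tau_{-m})u+(b_m\cdot m)\tau_{-m}u\}$, and $|y|\le C/\eps$ on its support. Hence $\|\cM u\|\le C\eps^{-1}\|\nabla u\|$ by \eqref{basic}. Since $g$ is supported on $\pt D$, Lemma~\ref{l.line} and \eqref{layer} give
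\[
 |\ip g{\cM u}|\le C\eps^{-1}\|g\|_{H^{-1}}\|u\|_{H^1(D_C)}\le C\eps^{-1}\|g\|_{H^{-1}}\cX .
\]
Multiplying \eqref{virial} by $\eps$, we find
\[
 \eps\|\nabla u\|^2\le C\big(\|f\|\|\nabla u\|+\|g\|_{H^{-1}}\cX+\eps\|f\|^2\big).
\]
Since $\cX^2=\|g\|_{H^{-1}}^2+\eps\|\nabla u\|^2+\eps^{-1}\|f\|^2$, Young's inequality completes the proof.
\end{proof}

The trace theorem gives $\|g\|_{H^{-1}}\le C\|\nabla u\|_{L^2(\pt D)}$. So Lemma~\ref{l.line} and Propositions~\ref{p.upper} and \ref{p.lower} prove \eqref{goal} for every $\bar\mu<\mu_*$. This completes the proofs of Theorems~\ref{t.stat} and \ref{t.main}.

\subsection{Failure above the critical energy}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
We first find $\xi_0$ such that $\mu_*$ is an eigenvalue of $L(\xi_0)$ and
\begin{equation}\label{zero}
 \Pi_0L_j\Pi_0=0,\qquad L_j=\pt_{\xi_j}L(\xi_0),\quad1\le j\le d,
\end{equation}
where $\Pi_0$ is the corresponding eigenprojection. If $\mu_*<\min\beta_2$, then by compactness $\mu_*$ is a critical value of the simple eigenvalue $\beta_1$. We take for $\xi_0$ a critical point at that level.

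Otherwise $\mu_*=\min\beta_2=\beta_2(\xi_0)$ for some $\xi_0$, and $\beta_1(\xi_0)<\mu_*$ by hypothesis. When $\xi_j$ varies, the eigenvalues near $\mu_*$ form analytic branches whose slopes are the eigenvalues of $\Pi_0L_j\Pi_0$; see \cite[Chapter VII]{Kato}. None of these branches goes below $\mu_*$. So all slopes vanish, and \eqref{zero} holds.

Let $\psi\ne0$ lie in the range of $\Pi_0$. By \eqref{zero}, there are $\psi_j\in H^1(\T^d)$ with $(L(\xi_0)-\mu_*)\psi_j=-L_j\psi$. Take a nonzero slow cutoff $\phi$ attached to a ball inside $\Om$, and set
\[
 w=e^{i\xi_0\cdot y}\Big(\phi\psi-i\sum_j\pt_j\phi\,\psi_j\Big).
\]
For periodic $\chi$ and smooth $\Phi$ we have the identity
\[
 L(e^{i\xi_0\cdot y}\Phi\chi)=e^{i\xi_0\cdot y}\Big(\Phi L(\xi_0)\chi-i\sum_j\pt_j\Phi\,L_j\chi-\chi A:\nabla^2\Phi\Big).
\]
It shows that the terms of $(L-\mu_*)w$ containing $\phi$ or $\nabla\phi$ cancel. Apart from the exponential factor, each remaining term is a periodic $H^{-1}$ distribution times a second or third derivative of $\phi$. Since $\|w\|\simeq\eps^{-d/2}$, we may normalize $w$ so that
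\[
 \|w\|=1,\qquad\|(L-\mu_*)w\|_{H^{-1}}\le C\eps^2 .
\]
Moreover, $w=0$ in $D_1$ when $\eps$ is small.

Let $L_D$ be the Dirichlet realization of $L$ in $D$. Put $w_0=\mathbf 1_{[0,\bar\mu]}(L_D)w$ and $u(s)=e^{is\sqrt{L_D}}w_0$. Since $\bar\mu>\mu_*>0$, the spectral theorem gives
\begin{gather*}
 \|w-w_0\|_{H^1(D)}+\|(L_D-\mu_*)u(s)\|_{L^2(D)}\le C\eps^2,\\
 \|u(s)-e^{is\sqrt{\mu_*}}w_0\|_{H^1(D)}\le C|s|\eps^2 .
\end{gather*}
Hence $\|\nabla w_0\|\simeq1$ and, for $0\le s\le T/\eps$,
\[
 \|u(s)\|_{H^1(D_1)}+\|Lu(s)\|_{L^2(D_1)}\le C(1+T)\eps .
\]
By Lemma~\ref{l.local}, the same bound holds for $\|\nabla u(s)\|_{L^2(\pt D)}$.

The function $u_\eps(x,t)=\eps u(x/\eps,t/\eps)$ solves \eqref{wave} with $N=\bar\mu\eps^{-2}$. Its energy is comparable to $\eps^d$, whereas $\int_{\pt\Om}|\nabla u_\eps|^2\dd\sigma\le C(1+T)^2\eps^{d+1}$ for $0\le t\le T$.
\end{proof}

\appendix
\section{A technical lemma}

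\begin{lemma}\label{l.local}
Assume \eqref{reg}. If $u\in C^1(\overline D)$ vanishes on $\pt D$ and $Lu=H\in L^2(D)$, then
\[
 \|\nabla u\|_{L^2(\pt D)}\le C\big(\|\nabla u\|_{L^2(D_1)}+\|H\|_{L^2(D_1)}\big).
\]
\end{lemma}

\begin{proof}
We use the boundary Schauder estimate \cite[Section 8.11]{GT} in the following form. Let $y\in\pt D$ and $0<r\le1$. If $Lw=0$ in $D\cap B(y,r)$ and $w=0$ on $\pt D\cap B(y,r)$, then
\[
 \sup_{D\cap B(y,r/2)}|\nabla w|\le C\Big(\fint_{D\cap B(y,r)}|\nabla w|^2\Big)^{1/2}.
\]

Fix $y\in\pt D$. Let $Q_j=D\cap B(y,2^{-j})$ and $a_j(y)=2^{-j}(\fint_{Q_j}|H|^2)^{1/2}$. Solve $Lw_j=H$ with $w_j\in H_0^1(Q_j)$. The energy estimate gives $(\fint_{Q_j}|\nabla w_j|^2)^{1/2}\le Ca_j$. Write
\[
 u=(u-w_0)+\sum_{j=1}^J(w_{j-1}-w_j)+w_J,
\]
and apply the Schauder estimate to each difference. Averaging $|\nabla u|$ over $Q_{J+1}$ and letting $J\to\infty$, we get
\[
 |\nabla u(y)|\le C\Big(\fint_{Q_0}|\nabla u|^2\Big)^{1/2}+C\sum_{j\ge0}a_j(y).
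\]
By Fubini's theorem, $\|a_j\|_{L^2(\pt D)}\le C2^{-j/2}\|H\|_{L^2(D_1)}$. In the same way, the first term on the right has $L^2(\pt D)$ norm at most $C\|\nabla u\|_{L^2(D_1)}$. Summing in $j$ proves the lemma.
\end{proof}

\end{document}
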